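\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newcommand{\HeadText}{}
\newtheorem{Headed}[equation]{\HeadText}
\newenvironment{topic}[1]{\renewcommand{\HeadText}{#1}\begin{Headed}}{\end{Headed}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\Fil}{\mathfrak F}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\ZK}{Z^{\mathrm{Kon}}}
\newcommand{\ZL}{Z^{\mathrm{LMO}}}

\begin{document}
\title[Configuration space integrals and surgery]{Configuration space integrals, the Kontsevich integral, and surgery}
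\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the configuration space integrals of perturbative Chern--Simons theory add up to the Kontsevich integral for links in $\R^3$, and to the Le--Murakami--Ohtsuki invariant for rational homology $3$-spheres and links in them. The first step is to show that the Bott--Taubes anomaly vanishes in every degree greater than one.
\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

A \emph{configuration space integral} of a link $L$ in a $3$-manifold $M$ is obtained from a graph by placing its univalent vertices on $L$ and its trivalent vertices in $M$, attaching a Gauss linking form to each edge, and integrating over all placements. These are the Feynman integrals of Chern--Simons theory \cite{Witten} at the trivial connection. When $M$ is a rational homology sphere and $L$ is framed, they add up to an invariant $Z(M,L)$. This is the work of many people, among them Axelrod and Singer \cite{AS}, Kontsevich \cite{KonFeynman}, Bott and Taubes \cite{BT}, Altschuler and Freidel \cite{AF}, Kuperberg and Thurston \cite{KT}, and Lescop, whose book \cite{Lescop} treats the general case.

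The same integrals appear in the operadic theory of knots. Dwyer and Hess \cite{DH} showed that for $m\ge4$ the space of derived maps from the associative operad to the little $m$-disk operad is a double delooping of the space of tangentially straightened long knots in $\R^m$. For $m=3$ their theorem still describes the limit of the Goodwillie--Weiss tower, and configuration space integrals are the means by which real-valued knot invariants are read off from that tower \cite{Volic}. One would like to know exactly which invariants they are.

The expected answer comes from quantum topology, which supplies the Kontsevich integral $\ZK(L)$ of a framed link in $S^3$ \cite{KonVass} \cite{LM} and its extension $\ZL(M,L)$ by surgery \cite{LMO} \cite{BGRT}. Our main theorem confirms this expectation.

\begin{thm}\label{Main} (\S\ref{Final})
For every framed link $L$, possibly empty, in an oriented rational homology $3$-sphere $M$,
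\[ Z(M,L)=\ZL(M,L). \]
In particular $Z(S^3,L)$ is the Kontsevich integral of $L$, and the Kontsevich--Kuperberg--Thurston invariant $Z(M)$ is the Le--Murakami--Ohtsuki invariant of $M$, in the normalization of \ref{Aarhus}.
\end{thm}

Both special cases have been open since the 1990s; see \cite{KT} and \cite{Lescop}. For links in $S^3$, Poirier \cite{Poirier} reduced the question to the vanishing of the higher terms of a universal series $\alpha$, the anomaly of Bott and Taubes. The terms of even degree vanish by symmetry, and he showed that those of degrees $3$ and $5$ vanish. Lescop \cite{LescopUnique} expressed $Z(S^3,L)$ in terms of $\ZK(L)$ and $\alpha$. For closed manifolds, $Z$ and $\ZL$ were known to have the same leading terms on the finite type filtration \cite{KT} \cite{Le}, and to distinguish the same rational homology spheres with first homology of a given order (see \cite{Moussard} and \cite{Lescop}). That does not determine either series from the other by a formula.

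The weight system $W_{\mathfrak g}$ of a simple Lie algebra takes $\ZL(M)$ to the Ohtsuki series \cite{KLO}. Together with the results of Habiro and L\^e \cite{HL}, Theorem \ref{Main} therefore ties the two mathematical readings of Witten's path integral to one another.

\begin{cor}
Let $M$ be an integral homology $3$-sphere and $\mathfrak g$ a simple complex Lie algebra. Then the Feynman series $W_{\mathfrak g}Z(M)\in\R[[h]]$ is the Ohtsuki series of $M$, with $q=e^h$. It lies in $\Z[[q-1]]$, and it is the Taylor series at $q=1$ of the unified Witten--Reshetikhin--Turaev invariant of $M$.
\end{cor}

\begin{topic}{More details}\label{Details}
A \emph{diagram} on an oriented $1$-manifold $L$ is a finite graph whose vertices are either univalent and placed on $L$, or trivalent and cyclically oriented. Components which miss $L$ are allowed. The \emph{degree} is half the number of vertices. Let $\A(L)$ be the degree completion of the real span of the diagrams, modulo the AS, IHX and STU relations \cite{BN}. The algebra $\A(\emptyset)$ acts on $\A(L)$ by disjoint union. An element $\xi$ of the algebra $\A(S^1)$ acts by connected sum on any component $K$, and we write $\xi_K$ for this action. Let $\gamma\in\A(S^1)$ be the diagram with one chord, and $\theta\in\A(\emptyset)$ the theta graph.

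Choose a point $\infty\in M\setminus L$, identify a neighborhood of it with a neighborhood of $\infty$ in $S^3$, and put $\check M=M\setminus\{\infty\}$. Let $C_2(M)$ be the usual compactification of the space of pairs $(x,y)$ of distinct points of $\check M$, and $\iota$ the involution which exchanges the points. This space has the real homology of $S^2$. Its boundary consists of the tangent sphere bundle $U\check M$ and a part at infinity. A parallelization $\tau$ of $\check M$, always taken to be standard near $\infty$, turns the direction from $x$ to $y$ into a map $\partial C_2(M)\to S^2$. Let $\psi_\tau$ be the pullback of the round area form of total area one.

A \emph{propagator} is a closed $2$-form $\omega$ on $C_2(M)$ with $\iota^*\omega=-\omega$, whose pullback to the boundary agrees with $\psi_\tau$ except over a compact subset of $\check M$. It is a \emph{$\tau$-propagator} if it agrees with $\psi_\tau$ on the whole boundary. Any propagator computes linking numbers. Set
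\begin{equation}\label{Raw}
 Z(M,L,\omega)=\sum_\Gamma\frac{[\Gamma]}{|\Aut\Gamma|}\int\bigwedge_{e}\omega_e\ \in\A(L).
\end{equation}
Here $\Gamma$ runs over the diagrams without looped edges, the integral is over the injective placements of its vertices, and $\omega_e$ is $\omega$ evaluated at the ends of the edge $e$. Local coordinates on the space of placements correspond to half-edges, and we orient the space by listing the two halves of each edge consecutively.

For a component $K$ of $L$, let $I_K(\omega)$ be the integral of $\omega$ over the ordered pairs of distinct points of $K$. Thus $\gamma_K$ has coefficient $I_K(\omega)/2$ in \ref{Raw}. Let $f_K\in\mathbb Q$ be the self-linking number given by the framing, and let $p_1(\tau)$ be the Pontryagin number of $\tau$ (see \ref{Connections}).
\end{topic}

We rely on four published results: the next three, and \ref{Variation}.

\begin{prop}\label{Invariance} \cite[Chs.~7--10]{Lescop}
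There are universal series of connected diagrams $\alpha\in\A(S^1)$ and $\beta\in\A(\emptyset)$, with degree one parts $\gamma/2$ and $\theta/12$, and an invariant $Z(M,L)$ of framed links, such that for every $\tau$-propagator $\omega$
\[ Z(M,L,\omega)=\exp\bigl(\tfrac14p_1(\tau)\beta\bigr)\prod_K\exp\bigl((I_K(\omega)-f_K)\alpha\bigr)_K\;Z(M,L).\]
\end{prop}

\begin{prop}\label{Comparison} \cite{Poirier} \cite{LescopUnique}
If $\alpha=\gamma/2$, then $Z(S^3,L)=\ZK(L)$ for every framed link $L$.
\end{prop}

Here $\ZK$ has the normalization in which it is a functor on tangles. Let $\nu$ be its value on the zero-framed unknot.

To describe surgery we allow diagrams to have \emph{legs}, that is, colored univalent vertices which do not lie on $L$. A \emph{strut} is an edge joining two legs; we write $ab$, $b^2$, and so on for struts with the indicated colors. Cut a component $K$ at a base point. Averaging over all orders of attachment gives an isomorphism $\chi$ of coalgebras from diagrams with legs of color $b$ to diagrams on the resulting interval \cite{BN}. Suppose that $\xi\in\A(K\cup L)$ has a lift to the interval for which
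\[ \chi^{-1}(\nu_K\,\xi)=e^{fb^2/2}\,P,\]
where $f\ne0$ and $P$ contains no strut $b^2$. Every group-like lift in which $\gamma_K$ has coefficient $f/2$ is of this form. Define $\int_K\xi\in\A(L)$ by joining all the $b$-legs of $P$ in pairs, in all possible ways, with weight $-1/f$ for each pair. For $\epsilon=\pm1$, let $U_\epsilon\in\A(\emptyset)$ be the result of applying $\int_K$ to the Kontsevich integral of the $\epsilon$-framed unknot $K$. This element is invertible.

\begin{prop}\label{Aarhus} \cite[Parts II and III]{BGRT}
The element $\int_K\xi$ does not depend on the lift. There is an invariant $\ZL(M,L)$ of framed links in rational homology spheres such that $\ZL(S^3,L)=\ZK(L)$ and
\[ \int_K\ZL(M,K\cup L)=U_{\sign f_K}\,\ZL(M_K,L)\]
whenever $f_K\neq0$, where $M_K$ is the result of surgery on $K$. The degree $d$ part of $\ZL(M,\emptyset)$ is $|H_1(M;\Z)|^{-d}$ times that of the invariant of \cite{LMO}.
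\end{prop}

In \cite{BGRT} all of the surgery components are integrated at once. The displayed formula is their definition combined with their theorem on iterated integration.

\begin{topic}{Method of proof}
There are two steps. The first determines the anomalies.
\end{topic}

\begin{thm}\label{Anomaly} (\S\ref{Gaussian})
The anomalies are $\alpha=\gamma/2$ and $\beta=\theta/12$.
\end{thm}

In the language of \cite{DH}, $\alpha$ measures the effect of changing the tangential straightening: a generator of $\pi_2S^2$ changes the framing by two, and so multiplies $Z$ by $\exp(\pm2\alpha)$. We carry out this change through connections which keep the tangent line parallel, and we write the form on each edge as a radial integral of a Gaussian. The directions normal to the knot can then be integrated out exactly. For a diagram of degree $d$ the result is the $d$-th power of a $2$-form on a surface.

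The second step shows that the integrals obey the rule which defines $\ZL$.

\begin{thm}\label{Surgery} (\S\ref{Hopf})
If $K\cup L$ is a framed link in a rational homology sphere $M$ and $f_K\ne0$, then
\[ \int_KZ(M,K\cup L)=U_{\sign f_K}\,Z(M_K,L).\]
\end{thm}

To prove this we insert a long collar $T^2\times[0,n]$ between a tubular neighborhood of $K$ and its exterior. A configuration with few vertices leaves some slab of the collar empty, and the propagator can be chosen so that the integral factors across an empty slab. The difference between the two sides of \ref{Surgery} is then expressed through a sequence of series $D_j$ which depend only on two solid tori and on $\sign f_K$. For the Hopf link the difference is zero, by the first step. This one example forces $D_j$ to tend to zero.

\begin{topic}{Some additional comments}
Several ingredients have been used before. Propagators attached to connections occur in \cite{AS} and \cite{BC}. For a flat line bundle, Lemma \ref{GaussianLemma} is the vanishing theorem of Balduf and Gaiotto \cite{BG}; see also Wang and Williams \cite{WW} and the Pfaffian forms of Brown, Hu and Panzer \cite{BHP}. The trace identity behind it is familiar from the theory of flat bundles \cite{BismutLott}. What we add is the curvature term and its application to $\alpha$.

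Khoroshkin and Willwacher \cite{KW} compute rotation equivariant graph integrals up to gauge equivalence. The assertion about $\beta$ in \ref{Anomaly} should be regarded as implicit in their theorem; we include it because our argument gives it at no extra cost.

The idea of making a propagator a product of closed forms on separated regions is due to Kuperberg and Thurston \cite{KT} and Lescop \cite{Lescop}, who use it to compute leading terms. Gluing of propagators is studied in a different framework in \cite{CMR}.
\end{topic}

\begin{topic}{Notation and terminology}
Cohomology has real coefficients. A subscript $x$ or $y$ on a form or function indicates pullback from the first or second point of a pair. A form is \emph{odd} if $\iota$, or the antipodal map of a sphere bundle, changes its sign. For an open manifold $Q$ without a chosen point at infinity, $C_2(Q)$ is the real blow-up of $Q\times Q$ along the diagonal.

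In any space of diagrams, $\Fil^k$ is the closed span of the diagrams with at least $k$ trivalent vertices. The intersection of the $\Fil^k$ is zero. By the STU relation, reordering the vertices on $L$ changes a diagram with $k$ trivalent vertices by an element of $\Fil^{k+1}$. Hence both $\chi$ and $\chi^{-1}$ preserve this filtration. So do joining legs, the actions of $\A(\emptyset)$ and $\A(S^1)$, and $\int_K$.
\end{topic}

\subsection*{Organization of the paper}
Section \ref{Gaussian} proves \ref{Anomaly} and extends \ref{Invariance} from parallelizations to connections. Section \ref{Collar} builds propagators on a long collar, and \S\ref{Cutting} uses them to cut the integrals along a torus. The last two sections deduce \ref{Surgery} and \ref{Main}.

\section{Gaussian forms and the proof of \ref{Anomaly}}\label{Gaussian}

In this section we compute how \ref{Raw} changes when the boundary value of the propagator moves through forms defined by connections.

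\begin{topic}{The variation formula}
Let $\mathcal E\to B$ be an oriented vector bundle of rank three over an oriented manifold. For a connected trivalent graph $\Gamma$, let $S(\Gamma,\mathcal E)\to B$ be the bundle of injective placements of the vertices in a fibre, modulo translations and dilations. Suppose instead that $\Gamma$ is a connected diagram with univalent vertices on an oriented line, and that $\mathcal E$ has a given oriented line subbundle. In this case we require the univalent vertices to lie on the subbundle in the prescribed order, and we divide by dilations and by translations along it.

Each oriented edge defines a map from $S(\Gamma,\mathcal E)$ to the sphere bundle of $\mathcal E$. These maps extend smoothly to a fibrewise compactification by manifolds with corners \cite[Ch.~8]{Lescop}. For an odd $2$-form $\psi$ on the sphere bundle, put
\[ J(\Gamma,\mathcal E,\psi)=\int_{S(\Gamma,\mathcal E)}\bigwedge_e\psi_e.\]
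\end{topic}

\begin{prop}\label{Variation} \cite[Ch.~9]{Lescop}
Let $\tilde\omega$ be a closed odd $2$-form on $[0,1]\times C_2(M)$. Suppose that its pullback to $[0,1]\times\partial C_2(M)$ agrees with $\psi_\tau$ except over a compact subset of $\check M$. Let $\omega_0,\omega_1$ be its values at the ends, and $\psi$ its pullback to $[0,1]\times U\check M$. Then
\[ Z(M,L,\omega_1)=\exp(v)\prod_K\exp(v_K)_K\;Z(M,L,\omega_0),\]
where each of $v$ and $v_K$ has the form
\[\sum_\Gamma\pm\frac{[\Gamma]}{|\Aut\Gamma|}J(\Gamma,T\check M,\psi),\]
with universal signs. For $v$, the sum is over connected trivalent graphs and the base is $[0,1]\times\check M$. For $v_K$, the sum is over connected diagrams on a line, the base is $[0,1]\times K$, and the line subbundle is $TK$.
\end{prop}

This is Stokes' theorem. The principal faces cancel by IHX and STU, and the hidden faces and the faces at infinity contribute nothing. What remains are the faces on which one whole component of a diagram collapses. We stress that $\psi$ is not required to come from a parallelization.

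\begin{topic}{Angular forms}
Give $\mathcal E$ a metric and a compatible connection $\nabla$. Let $\Th_\nabla$ be the Gaussian Thom form of Mathai and Quillen \cite{MQ}. It is closed, it is multiplicative under direct sums, and it is obtained from a universal equivariant form by the Chern--Weil construction. For the trivial real line, and for a Hermitian line bundle $\LL$ with curvature $F$, it is given by
\begin{equation}\label{Thom}
 \Th_\R=\pi^{-1/2}e^{-z^2}dz,\qquad
 \Th_\LL=\frac{i}{2\pi}\,e^{-|w|^2}\bigl(F+\nabla w\wedge\nabla\bar w\bigr).
\end{equation}
We write $c_1=iF/2\pi$ for the Euler form of $\LL$.

Pull $\Th_\nabla$ back along $(r,u)\mapsto ru$, where $r>0$ and $u$ is a unit vector, and integrate over $r$. The result is a $2$-form $\psi_\nabla$ on the sphere bundle. Since the rank is odd, $\Th_\nabla$ changes sign under $-1$ and pulls back to zero on the zero section. So $\psi_\nabla$ is odd and closed. For the flat connection of a parallelization $\tau$ it is $\psi_\tau$.
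\end{topic}

\begin{prop}\label{SplitCase}
Suppose that $B$ is compact and that $\mathcal E=\R\oplus\LL$ as a bundle with connection. Let $\Gamma$ be connected of degree $d$. Put $h=d$ if $\Gamma$ is a diagram on the line $\R$, and $h=d+1$ if $\Gamma$ is trivalent. Then
\[ J(\Gamma,\mathcal E,\psi_\nabla)=C_\Gamma\int_Bc_1^{\,h}\]
for a constant $C_\Gamma$. In particular $J$ vanishes if $2h>\dim B$. For the single chord, $C_\Gamma=\pm\frac12$.
\end{prop}

The proof depends on an exact Gaussian integral.

\begin{lem}\label{GaussianLemma}
Let $A\colon\R^k\to\R^q$ be an injective linear map, and let $s=(s_1,\dots,s_q)$ range over $(0,\infty)^q$. Then integration over the fibres of $\LL^{k}$ gives the following equality of forms on $B\times(0,\infty)^q$:
\[ \int_{w\in\LL^k}\ \bigwedge_{e=1}^q\Th_\LL\bigl(s_e(Aw)_e\bigr)=c_1^{\,q-k}.\]
\end{lem}

\begin{proof}[Proof of \ref{SplitCase} (given \ref{GaussianLemma})]
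Let $q$ be the number of edges, and let $x_e=(z_e,w_e)\in\R\oplus\LL$ be the difference between the ends of $e$. Up to sign, $J$ is the integral of $\bigwedge_e\Th_\nabla(r_ex_e/|x_e|)$ over $S(\Gamma,\mathcal E)\times(0,\infty)^q$. This integral converges absolutely, because the directions $x_e/|x_e|$ extend smoothly to the compactification and the integrand has Gaussian decay in each $r_e$. We may therefore substitute $r_e=s_e|x_e|$, ignore sets of measure zero, and integrate in any order.

Remove the translations by putting one vertex at the origin, choosing a univalent vertex if there is one. Remove the dilations by requiring the vector of all $\R$-coordinates of the vertices to have length one. This vector then ranges over an open subset $\Sigma$ of a sphere. The $\LL$-coordinates range freely over $\LL^k$, where $k$ is the number of trivalent vertices other than the chosen vertex. We have $w_e=(Aw)_e$ for an incidence matrix $A$, which is injective because $\Gamma$ is connected. Counting half-edges gives $q-k=h$.

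The integrand is $\bigwedge_e\Th_\R(s_ez_e)\wedge\bigwedge_e\Th_\LL(s_ew_e)$, and its first factor does not involve $w$. By \ref{GaussianLemma},
\[ J=\pm\int_Bc_1^{\,h}\cdot\int_{\Sigma\times(0,\infty)^q}\bigwedge_e\Th_\R(s_ez_e).\]
For the chord, $\Sigma$ is a point and the last integral is $\frac12$.
\end{proof}

\begin{proof}[Proof of \ref{GaussianLemma}]
Put $S=\operatorname{diag}(s_e)$, $y=SAw$ and $h=q-k$. Each of the forms $\nabla y_e\wedge\nabla\bar y_e$ has square zero. If $\sigma$ is their sum, it follows that
\[ \prod_e(F+\nabla y_e\wedge\nabla\bar y_e)=\sum_jF^{q-j}\sigma^j/j!\,.\]
The product can therefore be computed from the components of $\nabla y$ in any orthonormal basis of $\R^q$, even one which depends on $s$.

Locally in $s$, choose matrices $P$ and $Q$ whose columns are orthonormal bases of the image of $SA$ and of its orthogonal complement. Write $y=P\xi$, and use $\xi\in\LL^k$ as the fibre coordinate. The components of $\nabla y$ are
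\[ \eta=\nabla\xi+P^tdP\,\xi\qquad\text{and}\qquad\Lambda\xi,\quad\text{where }\Lambda=Q^tdP.\]
So the integrand is
\[ \Bigl(\frac i{2\pi}\Bigr)^qe^{-|\xi|^2}\prod_{j=1}^k(F+\eta_j\wedge\bar\eta_j)\prod_{j=1}^h\bigl(F+(\Lambda\xi)_j\wedge(\Lambda\bar\xi)_j\bigr).\]
Only the first product contains vertical differentials, so the fibre integral must use all of the $\eta_j\wedge\bar\eta_j$. What is left is $(i/2\pi)^h$ times the mean of the second product for the standard complex Gaussian measure. Evaluate this mean by Wick's formula. The entries of $\Lambda$ anticommute, so the sum over pairings is a determinant, and the mean is
\[ \det(F+R),\qquad R=\Lambda\wedge\Lambda^t.\]

Now let $D=S^{-1}dS$. Since $P=SAC$ for an invertible matrix $C(s)$, we have $dP=DP+PC^{-1}dC$, and hence $\Lambda=Q^tDP$. The matrix $D$ is a diagonal matrix of $1$-forms, so $D\wedge D=0$. Therefore
\[ R=Q^tD\,(1-QQ^t)\,DQ=-(Q^tDQ)^2.\]
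A positive even power of a matrix of $1$-forms has trace zero. Thus all positive powers of $R$ have trace zero. The entries of $R$ commute, and Newton's identities give $\det(F+R)=F^h$.
\end{proof}

\begin{topic}{Adapted connections}\label{Connections}
An \emph{adapted connection} for $(M,L)$ is a metric on $T\check M$ with a compatible connection $\nabla$, both standard near $\infty$, such that the tangent line of $L$ is parallel along $L$. For instance, there are parallelizations whose first vector is tangent to $L$, and their flat connections are adapted. A \emph{$\nabla$-propagator} is a propagator whose pullback to $U\check M$ is $\psi_\nabla$. These exist, because $H^3(C_2(M),\partial)\cong H_3(C_2(M))=0$.

Let $B_M$ be the complement of a small ball about $\infty$. Choose an oriented cobordism $W$ from the standard ball to $B_M$ which is a product along the boundary spheres. Give $TW$ a connection which is the product extension of $\nabla$ near $B_M$ and is standard near the rest of $\partial W$. Put
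\[ p_1(\nabla)=\int_Wp_1-3\operatorname{signature}(W).\]
By the signature theorem this is independent of the choices. For the flat connection of $\tau$ it is the usual $p_1(\tau)$.
\end{topic}

\begin{lem}\label{ChangeConnection}
There is a universal constant $C$ with the following property. If $\nabla_0,\nabla_1$ are adapted and $\omega_i$ is a $\nabla_i$-propagator, then
\[ Z(M,L,\omega_1)=\exp\bigl(C(p_1(\nabla_1)-p_1(\nabla_0))\theta\bigr)\prod_K\exp(a_K\gamma)_K\;Z(M,L,\omega_0),\]
where $2a_K=I_K(\omega_1)-I_K(\omega_0)$. If the $\nabla_i$ come from parallelizations whose first vectors are tangent to $K$, then $2a_K$ is, up to sign, the number of turns of one normal frame relative to the other along $K$.
\end{lem}

\begin{proof}
By a partition of unity, join $\nabla_0$ to $\nabla_1$ by a metric connection $\tilde\nabla$ over $[0,1]\times\check M$ which is standard near $\infty$ and preserves $TL$ over $[0,1]\times L$. The forms $\omega_0$, $\omega_1$, $\psi_{\tilde\nabla}$ and the standard form at infinity define a closed form on the boundary of $[0,1]\times C_2(M)$. The obstruction to a closed extension lies in a group dual to $H_4(C_2(M))=0$. Take the odd part of an extension and apply \ref{Variation}.

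Over the surface $[0,1]\times K$ the connection splits as $\R\oplus\LL$. By \ref{SplitCase} only the chord contributes to $v_K$, so $v_K=a_K\gamma$ with $2a_K=\pm\int c_1$. This gives the last assertion. Comparing the coefficients of $\gamma_K$ gives the other formula for $a_K$.

Let $\Gamma$ be trivalent of degree $d$. The integrand of $J$ has degree $6d$, and the fibre of $S(\Gamma,\mathcal E)$ has dimension $6d-4$. The Chern--Weil construction commutes with fibre integration, so the fibre integral is a universal $SO(3)$-invariant quadratic polynomial in the curvature. It is thus $C'_\Gamma\,p_1$ for a constant $C'_\Gamma$. To find the constant, take $\R\oplus\LL$ over $\mathbb{CP}^2$ with $\int c_1^2=1$. By \ref{SplitCase}, $C'_\Gamma=0$ for $d>1$. Hence $v$ is a universal multiple of $\theta\int p_1(\tilde\nabla)$, and this integral is $p_1(\nabla_1)-p_1(\nabla_0)$.
\end{proof}

\begin{proof}[Proof of \ref{Anomaly}]
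Compare \ref{ChangeConnection} with \ref{Invariance} for two parallelizations of $\R^3$. First let $L$ be empty and let the Pontryagin numbers be different. This gives $\beta=4C\theta$. So $\beta$ equals its degree one part $\theta/12$, and $C=1/48$.

Next let $L$ be a knot $K$, and let both parallelizations have first vector tangent to $K$. Arrange that their normal frames differ by two full turns, which is possible because $\pi_1SO(3)=\Z/2$. The series $Z(S^3,K,\omega_0)$ is invertible in $\A(S^1)$, so the comparison gives $2a_K\alpha=a_K\gamma$. Here $a_K=\pm1$.
\end{proof}

Applying \ref{ChangeConnection} once more, with $\nabla_0$ coming from a parallelization, gives the form of \ref{Invariance} which we need.

\begin{prop}\label{ConnectionInvariance}
If $\nabla$ is adapted and $\omega$ is a $\nabla$-propagator, then
\[ Z(M,L,\omega)=e^{p_1(\nabla)\theta/48}\prod_K\exp\bigl(\tfrac12(I_K(\omega)-f_K)\gamma\bigr)_K\;Z(M,L).\]
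\end{prop}

\section{Propagators on a long collar}\label{Collar}

We now construct propagators before and after a surgery which can be compared term by term. The construction has a fixed part, chosen once for the rest of the paper, and a part which depends on the surgery.

\begin{topic}{The setting}
The fixed part is as follows. Let $T=\R^2/\Z^2$, with coordinate circles $\mu,\lambda$ and dual constant $1$-forms $m,l$. Let $N=T\times\R$, with last coordinate $t$, with its flat connection, and with the orientation $dt\wedge m\wedge l$. Let $V$ and $V'$ be solid tori with boundary $T$ in which $\mu$ and $\lambda$, respectively, bound disks. Attach $T\times[0,\infty)$ to each, call the results $V_+$ and $V'_+$, and put $t=0$ on $V$ and $V'$. Let $K$ be the core of $V$, oriented and framed by $\lambda$. Extend $l$ to a closed form on $V_+$, and $m$ to a closed form on $V'_+$. Extend the flat metric and connection over both solid tori, in such a way that $TK$ is parallel along $K$.

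A \emph{surgery problem} is a triple $(M,K,L)$ as in \ref{Surgery}; we write $f=f_K$. Use the framing to identify a tubular neighborhood of $K$ with $V$, and let $E$ be the exterior. It contains $L$ and $\infty$. For $n\ge8$ put
\[ M_n=V\cup T\times[0,n]\cup E,\qquad M'_n=V'\cup T\times[0,n]\cup E,\]
with $t=n$ on $E$. These are copies of $M$ and $M_K$. A single choice of connection on $E$ gives adapted connections $\nabla$ for $(M_n,K\cup L)$ and $\nabla'$ for $(M'_n,L)$. Let $E_+=T\times(-\infty,n]\cup E$. Choose a closed $1$-form $\zeta$ on $E_+$ which represents linking with $K$, vanishes near $\infty$, and equals $m+fl$ on the collar.
\end{topic}

\begin{prop}\label{NormalForm}
There are closed odd forms $\omega_V$ on $C_2(V_+)$ and $\omega_{V'}$ on $C_2(V'_+)$, independent of the surgery problem, with the following property. For every surgery problem and every $n\ge8$ there are a $\nabla$-propagator $\omega$ on $M_n$, a $\nabla'$-propagator $\omega'$ on $M'_n$, and a $2$-form $\kappa$ on $E_+\setminus\{\infty\}$, such that for $3\le j\le n-4$:
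\begin{enumerate}
\item where $t_x,t_y<j$,
\[\omega=\omega_V+f\,l_x\wedge l_y,\qquad\omega'=\omega_{V'}-f^{-1}m_x\wedge m_y;\]
\item where $t_x<j$ and $t_y>j+1$,
\[\omega=l_x\wedge\zeta_y+\kappa_y,\qquad\omega'=-f^{-1}m_x\wedge\zeta_y+\kappa_y;\]
\item where $t_x,t_y>j+1$,
\[\omega'=\omega-f^{-1}\zeta_x\wedge\zeta_y.\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The collar.} Regard $N$ as a group. There is a closed $2$-form $g$ on $N\setminus\{0\}$ which equals the Gauss form near $0$ and equals $\pm\frac12m\wedge l$ where $\pm t\ge1$. Indeed, the only obstruction is that the fluxes must balance, and they do. By averaging we can assume that $g$ changes sign under inversion. Put $u=l_x\wedge m_y+m_y\wedge l_y$. Then $u+\iota^*u=(m_y-m_x)\wedge(l_y-l_x)$, so the closed odd form
\[ \omega_N=(y-x)^*g+\tfrac12(u-\iota^*u)\]
equals $u$ where $t_y\ge t_x+1$. Similarly, the closed odd form
\[ \omega'_N=\omega_N-l_x\wedge m_y-m_x\wedge l_y\]
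equals $u'=-m_x\wedge l_y+m_y\wedge l_y$ there. Both pull back to the flat angular form on the sphere bundle. They are related by
\begin{equation}\label{Polarization}
 \omega'_N-f^{-1}m_x\wedge m_y=\omega_N+f\,l_x\wedge l_y-f^{-1}\zeta_x\wedge\zeta_y.
\end{equation}

\emph{An obstruction group.} In each of the extension problems below, a closed odd form is prescribed on the boundary faces and near the pairs which have a point outside a certain open $3$-manifold $Q$. Choose any odd extension $\varpi$. Then $d\varpi$ is a relative cocycle, and its class lies in the odd part of $H^3_c(Q\times Q\setminus\Delta)$. If this class is zero, subtracting an odd relative primitive from $\varpi$ solves the problem. The involution acts trivially on the cohomology of the diagonal $\Delta$, so the obstruction group is the odd part of $H^3_c(Q\times Q)$.

\emph{The solid tori.} Where $t_y>2$, prescribe the form $\omega_N$ if $t_x>0$, and the form $u$ if $t_x\le t_y-1$. The second formula makes sense because $l$ has been extended over $V$. Use oddness where $t_x>2$, and prescribe the angular form of the connection on the sphere bundle. Take $Q=\{t<3\}\subset V_+$. Its compactly supported cohomology lies in degrees $2$ and $3$, so $H^3_c(Q\times Q)=0$. We obtain $\omega_V$, with the prescribed values wherever $t_y\ge3$. The form $\omega_{V'}$ is obtained in the same way from $\omega'_N$ and $u'$.

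\emph{The exterior.} Choose a closed form $\kappa$ which equals $m\wedge l$ on the collar and equals the pullback of the unit area form near $\infty$; again the fluxes balance. Where $t_x<n-2$, prescribe $\omega_N+f\,l_x\wedge l_y$ if $t_y<n$, and $l_x\wedge\zeta_y+\kappa_y$ if $t_y\ge t_x+1$. Extend by oddness, and prescribe the boundary values of a $\nabla$-propagator. These prescriptions are compatible.

Take $Q=\{t>n-3\}\setminus\{\infty\}\subset E_+$. By duality $H^1_c(Q)$ and $H^2_c(Q)$ are one-dimensional. The first is spanned by $d\rho$, where $\rho$ is a function of $t$ equal to $1$ for $t\le n-2$ and to $0$ for $t\ge n-1$. The second is spanned by a closed form $\delta$ with compact support in the interior of $E\setminus\{\infty\}$. The obstruction group is therefore spanned by the differential of
\[\rho_x\delta_y-\rho_y\delta_x.\]
Adding a multiple of this form to $\varpi$ leaves the boundary values unchanged, and it changes the other prescriptions exactly by adding that multiple of $\delta$ to $\kappa$. So for a suitable $\kappa$ the obstruction vanishes. We obtain a closed odd form $\omega_E$ with the prescribed boundary values, and with the prescribed values wherever $t_x\le n-3$.

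\emph{Assembly.} Where $t_x,t_y\le n-3$, define $\omega$ and $\omega'$ by the formulas in (1). Where $t_x,t_y\ge3$, put $\omega=\omega_E$ and define $\omega'$ by (3). Where $t_x\le n-3$, $t_y\ge3$ and $t_y\ge t_x+1$, use the formulas in (2), and use oddness on the mirror image of this region. The interiors of the four regions cover all pairs. The definitions of $\omega$ agree on overlaps by construction. Those of $\omega'$ agree by \ref{Polarization} and the identity $l-f^{-1}\zeta=-f^{-1}m$ on the collar. Finally, a form $\eta_x\wedge\eta_y$ pulls back to zero on the sphere bundle, and $\zeta$ vanishes near $\infty$, so the boundary values are correct.
\end{proof}

\begin{lem}\label{LocalCorrections}
There are constants $p_0$ and $I_0$, independent of $n$ and of the surgery problem, such that
\[ p_1(\nabla')=p_1(\nabla)+p_0-3\sign f\qquad\text{and}\qquad I_K(\omega)=I_0+f.\]
For each component $K'$ of $L$, the number $I_{K'}-f_{K'}$ is the same for $(M_n,\omega)$ as for $(M'_n,\omega')$.
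\end{lem}

\begin{proof}
The trace of the surgery is the union of a product cobordism and a fixed $4$-ball, which is a cobordism from $V$ to $V'$ relative to the boundary. Use the product connection on the first part, where the Pontryagin form then vanishes. Use a fixed connection on the $4$-ball, and let $p_0$ be the integral of its Pontryagin form. The trace has signature $\sign f$, and signatures add when we attach it to the cobordism $W$ of \ref{Connections}. This proves the first formula.

The second follows from \ref{NormalForm}(1) and $\int_Kl=1$, with $I_0=I_K(\omega_V)$. For the last assertion, compute $f_{K'}$ by integrating the propagator over the product of $K'$ with its parallel. By \ref{NormalForm}(3), both $I_{K'}$ and $f_{K'}$ change by $-f^{-1}(\int_{K'}\zeta)^2$.
\end{proof}

\section{Cutting along a torus}\label{Cutting}

In this section we separate the contribution of the solid tori to \ref{Raw} from that of the exterior. Only Fubini's theorem is used. All the integrands are smooth on compactified configuration spaces, so we may restrict them to measurable subsets at will.

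\begin{topic}{Integrals with legs}\label{Legs}
Let $Q$ be a region containing a link $L$, let $\omega$ be an odd $2$-form on pairs of its points, and let $\eta$ be a $1$-form on $Q$. Define $Z(Q,L,\omega;\eta)$ as in \ref{Raw}, except that the diagrams may have legs of one color, though no struts. The legs are not placed in $Q$. An edge from a placed vertex to a leg contributes $\eta$, evaluated at that vertex. The half-edges at placed vertices are listed in the same order as the factors of the integrand to which they belong, so the result does not depend on an ordering of the legs.

If base points are chosen on $L$, this series lifts to diagrams on intervals. The lift is group-like, since the product of two integrals is the sum of the integrals for all the ways of interleaving their vertices on $L$.

Write $e^{s\partial^2/2}$ for the operator which joins some of the legs in pairs, in all possible ways, with weight $s$ for each pair. Write $\langle X,B\rangle$ for the sum over all ways of matching the legs of $X$ bijectively with those of $B$. We use this pairing only when $B$ has no struts, and then it is a finite sum in each degree. Clearly
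\begin{equation}\label{Adjoint}
 \langle X,e^{s\partial^2/2}B\rangle=\langle e^{sa^2/2}X,B\rangle,
\end{equation}
where $a$ is the color of the legs.
\end{topic}

\begin{lem}\label{Rules}
\textup{(1)} $Z(Q,L,\omega+s\,\eta_x\wedge\eta_y;\eta)=e^{s\partial^2/2}Z(Q,L,\omega;\eta)$.

\textup{(2)} Suppose that $(Q,L)$ is the disjoint union of $(Q_1,L_1)$ and $(Q_2,L_2)$, and that $\omega=\eta_x\wedge\zeta_y+\kappa_y$ on $Q_1\times Q_2$. Then
\[ Z(Q,L,\omega)=\bigl\langle Z(Q_1,L_1,\omega;\eta),\,Z(Q_2,L_2,\omega;\zeta)\bigr\rangle.\]
Both statements remain true if a condition is imposed on the set of positions of the trivalent vertices, in $Q$ for \textup{(1)} and in $Q_2$ for \textup{(2)}.
\end{lem}

\begin{proof}
For (1), expand the product over the edges, and cut each edge which carries $\eta_x\wedge\eta_y$ into two legs. Joining two legs at the same vertex gives zero by AS, so it does not matter that looped edges are omitted. The signs agree by the convention in \ref{Legs}. To see that the symmetry factors agree, write each sum as a sum over diagrams with labeled vertices and half-edges.

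For (2), fix the set of vertices which lie in $Q_1$. The dimension of their space of placements is the number of half-edges at these vertices. If some edge from $Q_1$ to $Q_2$ carries $\kappa_y$, then the integrand has smaller degree than this in these variables, and the term is zero. In the remaining term, cut all of the edges from $Q_1$ to $Q_2$. Both arguments are identities between integrands, which gives the last sentence.
\end{proof}

Let $\Phi$ be a series with legs of color $b$ and no struts. Define $G_f\Phi$ in three steps: apply $e^{-\partial^2/2f}$; recolor each remaining leg $a$, with weight $-1/f$; and multiply by $e^{-a^2/2f}$. The operator $G_f$ is $\A(\emptyset)$-linear and injective, and it preserves the number of trivalent vertices.

Given a surgery problem and $n\ge8$, call $S_j=T\times(j,j+1)$ the \emph{$j$-th slab}. For $3\le j\le n-4$, let $B_j$ be the part of $Z(\{t>j+1\},L,\omega;\zeta)$ coming from the placements which have a trivalent vertex in each of $S_{j+1},\dots,S_{n-4}$. We give its legs the color $a$. There is no condition on $B_{n-4}$, while $B_j\in\Fil^1$ for $j<n-4$.

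\begin{prop}\label{Gluing}
There are series $\Phi_j$ and $\Psi_j$ $(j\ge3)$, with legs of color $b$ and no struts, which are independent of $n$ and of the surgery problem and have the following property. For $n\ge k+8$, modulo $\Fil^{k+1}$,
\begin{align*}
 Z(M'_n,L,\omega')&\equiv\sum_{j=n-4-k}^{n-4}\langle G_f\Phi_j,B_j\rangle,\\
 \int_K(e^{-I_0\gamma/2})_K\,Z(M_n,K\cup L,\omega)&\equiv\sum_{j=n-4-k}^{n-4}\langle G_f\Psi_j,B_j\rangle.
\end{align*}
\end{prop}

\begin{proof}
It is enough to consider the terms of \ref{Raw} with at most $k$ trivalent vertices. The links miss the collar, so a placement of such a diagram leaves at least one of the $k+1$ slabs $S_{n-4-k},\dots,S_{n-4}$ empty. Sort the placements according to the last empty slab $S_j$ in this list. Up to measure zero, a placement with a given $j$ consists of an arbitrary placement in $\{t<j\}$ together with a placement in $\{t>j+1\}$ of the kind used to define $B_j$. By \ref{NormalForm}(2), the factorization \ref{Rules}(2) applies.

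Consider first $M'_n$, and put
\[ \Phi_j=Z(V'_+\cap\{t<j\},\emptyset,\omega_{V'};m).\]
By \ref{NormalForm}(1) and \ref{Rules}(1), the inner factor is $e^{-\partial^2/2f}\Phi_j$, with each remaining leg weighted by $-1/f$. By \ref{NormalForm}(3) and \ref{Rules}(1), the outer factor is $e^{-\partial^2/2f}B_j$. Now \ref{Adjoint} gives the first congruence.

For $M_n$, cut $K$ at a fixed base point, and put
\[ X_j=Z(V_+\cap\{t<j\},K,\omega_V;l),\]
with legs of color $a$. The same argument gives
\[ Z(M_n,K\cup L,\omega)\equiv\sum_j\langle e^{f\partial_a^2/2}X_j,B_j\rangle.\]
The series $X_j$ is group-like, $\int_Kl=1$, and $I_K(\omega_V)=I_0$. Hence
\[ \chi^{-1}\bigl((\nu e^{-I_0\gamma/2})_KX_j\bigr)=e^{ab}\,Y_j(a,b)\]
for a series $Y_j$ without struts. Operations on $a$-legs commute with operations on $K$, and
\[ e^{f\partial_a^2/2}\bigl(e^{ab}Y_j\bigr)=e^{fb^2/2}\,e^{ab}\,\bigl(e^{f\partial_a^2/2}Y_j\bigr)(a+fb,\,b).\]
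Pairing the $a$-legs with $B_j$ creates no strut $b^2$, so $\int_K$ may be applied before this pairing. It removes $e^{fb^2/2}$ and joins the $b$-legs in pairs with weight $-1/f$. The struts $ab$ which are joined to one another give $e^{-a^2/2f}$. The total weights for the possible fates of the original legs of $Y_j$ are as follows.
\[
\begin{array}{ll}
\text{a $b$-leg becomes an $a$-leg}&-1/f\\
\text{two $b$-legs are joined}&-1/f\\
\text{an $a$-leg remains an $a$-leg}&1+f(-1/f)=0\\
\text{two $a$-legs are joined}&f+f^2(-1/f)=0\\
\text{an $a$-leg is joined to a $b$-leg}\qquad&f(-1/f)=-1
\end{array}
\]
Let $\Psi_j$ be obtained from $Y_j$ by joining every $a$-leg to a $b$-leg, in all possible ways, with weight $-1$ for each. This does not involve $f$, and the table says that the result of applying $\int_K$ is $G_f\Psi_j$. The second congruence follows.
\end{proof}

\section{The Hopf link and the proof of \ref{Surgery}}\label{Hopf}

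Fix $\epsilon=\pm1$, and put
\[ c_\epsilon=U_\epsilon\,e^{-(p_0-3\epsilon)\theta/48},\qquad D_j=\Psi_j-c_\epsilon\Phi_j.\]
For a surgery problem with $\sign f=\epsilon$, define the \emph{defect} to be
\[ \mathcal D(M,K,L)=\int_KZ(M,K\cup L)-U_\epsilon Z(M_K,L).\]
Subtract $c_\epsilon$ times the first congruence of \ref{Gluing} from the second, and rewrite the left sides using \ref{ConnectionInvariance} and \ref{LocalCorrections}. The result is that for $n\ge k+8$,
\begin{equation}\label{Defect}
 H\cdot\mathcal D(M,K,L)\equiv\sum_{j=n-4-k}^{n-4}\langle G_fD_j,B_j\rangle\mod\Fil^{k+1},
\end{equation}
where
\[ H=e^{p_1(\nabla)\theta/48}\prod_{K'\subset L}\exp\bigl(\tfrac12(I_{K'}(\omega)-f_{K'})\gamma\bigr)_{K'}.\]
Both $H$ and its inverse preserve the filtration.

\begin{prop}\label{Decay}
For each $k$, the series $D_j$ lies in $\Fil^k$ for all sufficiently large $j$.
\end{prop}

\begin{proof}[Proof of \ref{Surgery} (given \ref{Decay})]
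Fix $k$. If $n$ is large enough, every $D_j$ which occurs in \ref{Defect} lies in $\Fil^{k+1}$, and so the defect does too. The defect does not depend on $n$, and $k$ is arbitrary. Hence the defect is zero.
\end{proof}

\begin{proof}[Proof of \ref{Decay}]
Consider the surgery problem in which $M=S^3$, $K$ is the $\epsilon$-framed unknot, and $L$ is a meridian of $K$ with $\int_L\zeta=1$. Here $M_K$ is again $S^3$. By \ref{Anomaly} and \ref{Comparison}, both values of $Z$ in the defect are Kontsevich integrals. By \ref{Aarhus}, the defect is zero.

We argue by induction on $k$; the case $k=0$ is vacuous. Suppose that $D_j\in\Fil^k$ for $j\ge j_0$, and take any $n\ge k+8$ with $n-4-k\ge j_0$. In \ref{Defect}, the terms with $j<n-4$ lie in $\Fil^{k+1}$, because for these $B_j\in\Fil^1$. Therefore
\[ \langle G_\epsilon D_{n-4},B_{n-4}\rangle\in\Fil^{k+1}.\]

Closing an interval to a circle gives an isomorphism on spaces of diagrams without legs \cite{BN}. So $\chi^{-1}$ identifies $\A(L)$, with its filtration, with the space of series with legs of a single color $c$. The lift of $B_{n-4}$ to the interval is group-like, and thus
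\[ \chi^{-1}B_{n-4}\equiv e^{I_L(\omega)c^2/2}\,e^{ac}\mod\Fil^1.\]
Pairing with $e^{ac}$ just changes the color $a$ to $c$. It follows that
\[ e^{I_L(\omega)c^2/2}\,(G_\epsilon D_{n-4})(c)\in\Fil^{k+1}.\]
The first factor is invertible, and $G_\epsilon$ is injective and preserves the number of trivalent vertices. So $D_{n-4}\in\Fil^{k+1}$. This holds for all large $n$, which completes the induction.
\end{proof}

\begin{rem}
The argument contains a check on the constants. The series $\Phi_j$ and $\Psi_j$ do not depend on $\epsilon$, so \ref{Decay} forces $c_{+1}=c_{-1}$, that is, $U_{+1}=e^{-\theta/8}U_{-1}$. This agrees with the values of $U_{\pm1}$ which Bar-Natan and Lawrence \cite{BNL} obtain from the wheeling theorem.
\end{rem}

\section{The main theorem}\label{Final}

It remains to reach an arbitrary pair $(M,L)$ from the sphere without leaving the class of rational homology spheres.

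\begin{proof}[Proof of \ref{Main}]
By the Lickorish--Wallace theorem, $M$ is obtained by surgery on a framed link $K_1\cup\dots\cup K_r\subset S^3$, and we may take $L$ to lie in the complement of this link. The linking matrix $\Lambda$ of the $K_i$ is nonsingular. Handle slides replace $\Lambda$ by $g^t\Lambda g$ for an arbitrary $g\in SL_r(\Z)$. The condition that all leading principal minors of $g^t\Lambda g$ be nonzero defines a nonempty Zariski open subset of $SL_r(\R)$, and $SL_r(\Z)$ is Zariski dense. So we may assume that the leading principal minors $\Delta_0=1,\Delta_1,\dots,\Delta_r$ of $\Lambda$ are nonzero.

Let $M^i$ be the result of surgery on $K_1\cup\dots\cup K_i$, and let $L^i=K_{i+1}\cup\dots\cup K_r\cup L$. Each $M^i$ is a rational homology sphere, and $K_i$ has self-linking number $\Delta_i/\Delta_{i-1}\ne0$ in $M^{i-1}$. The equality
\[ Z(M^i,L^i)=\ZL(M^i,L^i)\]
holds for $i=0$ by \ref{Anomaly} and \ref{Comparison}. It passes from $i-1$ to $i$ by \ref{Surgery} and \ref{Aarhus}, since $U_{\pm1}$ are invertible. The case $i=r$ is the theorem.
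\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} D.~Altschuler and L.~Freidel, \emph{Vassiliev knot invariants and Chern--Simons perturbation theory to all orders}, Comm. Math. Phys. \textbf{187} (1997).

\bibitem{AS} S.~Axelrod and I.~M. Singer, \emph{Chern--Simons perturbation theory II}, J. Differential Geom. \textbf{39} (1994).

\bibitem{BG} P.-H. Balduf and D.~Gaiotto, \emph{Combinatorial proof of a non-renormalization theorem}, arXiv:2408.03192.

\bibitem{BN} D.~Bar-Natan, \emph{On the Vassiliev knot invariants}, Topology \textbf{34} (1995).

\bibitem{BGRT} D.~Bar-Natan, S.~Garoufalidis, L.~Rozansky and D.~P. Thurston, \emph{The \AA rhus integral of rational homology $3$-spheres I, II, III}, Selecta Math. \textbf{8} (2002) and \textbf{10} (2004).

\bibitem{BNL} D.~Bar-Natan and R.~Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. \textbf{140} (2004).

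\bibitem{BismutLott} J.-M. Bismut and J.~Lott, \emph{Flat vector bundles, direct images and higher real analytic torsion}, J. Amer. Math. Soc. \textbf{8} (1995).

\bibitem{BC} R.~Bott and A.~S. Cattaneo, \emph{Integral invariants of $3$-manifolds}, J. Differential Geom. \textbf{48} (1998).

\bibitem{BT} R.~Bott and C.~Taubes, \emph{On the self-linking of knots}, J. Math. Phys. \textbf{35} (1994).

\bibitem{BHP} F.~Brown, S.~Hu and E.~Panzer, \emph{Unstable cohomology of $GL_{2n}(\Z)$ and the odd commutative graph complex}, arXiv:2406.12734.

\bibitem{CMR} A.~S. Cattaneo, P.~Mnev and N.~Reshetikhin, \emph{Perturbative quantum gauge theories on manifolds with boundary}, Comm. Math. Phys. \textbf{357} (2018).

\bibitem{DH} W.~Dwyer and K.~Hess, \emph{Long knots and maps between operads}, Geom. Topol. \textbf{16} (2012).

\bibitem{HL} K.~Habiro and T.~T.~Q. L\^e, \emph{Unified quantum invariants for integral homology spheres associated with simple Lie algebras}, Geom. Topol. \textbf{20} (2016).

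\bibitem{KW} A.~Khoroshkin and T.~Willwacher, \emph{Real models for the framed little $n$-disks operads}, arXiv:1705.08108.

\bibitem{KonVass} M.~Kontsevich, \emph{Vassiliev's knot invariants}, Adv. Soviet Math. \textbf{16}, Part 2 (1993).

\bibitem{KonFeynman} M.~Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol.~II, Birkh\"auser, 1994.

\bibitem{KT} G.~Kuperberg and D.~P. Thurston, \emph{Perturbative $3$-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem{KLO} T.~Kuriya, T.~T.~Q. Le and T.~Ohtsuki, \emph{The perturbative invariants of rational homology $3$-spheres can be recovered from the LMO invariant}, J. Topol. \textbf{5} (2012).

\bibitem{Le} T.~T.~Q. Le, \emph{An invariant of integral homology $3$-spheres which is universal for all finite type invariants}, Amer. Math. Soc. Transl. Ser.~2 \textbf{179} (1997).

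\bibitem{LM} T.~T.~Q. Le and J.~Murakami, \emph{The universal Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math. \textbf{102} (1996).

\bibitem{LMO} T.~T.~Q. Le, J.~Murakami and T.~Ohtsuki, \emph{On a universal perturbative invariant of $3$-manifolds}, Topology \textbf{37} (1998).

\bibitem{LescopUnique} C.~Lescop, \emph{About the uniqueness of the Kontsevich integral}, J. Knot Theory Ramifications \textbf{11} (2002).

\bibitem{Lescop} C.~Lescop, \emph{Invariants of links and $3$-manifolds from graph configurations}, EMS Press, 2024; arXiv:2001.09929.

\bibitem{MQ} V.~Mathai and D.~Quillen, \emph{Superconnections, Thom classes, and equivariant differential forms}, Topology \textbf{25} (1986).

\bibitem{Moussard} D.~Moussard, \emph{Finite type invariants of rational homology $3$-spheres}, Algebr. Geom. Topol. \textbf{12} (2012).

\bibitem{Poirier} S.~Poirier, \emph{The configuration space integral for links and tangles in $\R^3$}, arXiv:math/0005085; in part in Algebr. Geom. Topol. \textbf{2} (2002).

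\bibitem{Volic} I.~Voli\'c, \emph{Finite type knot invariants and the calculus of functors}, Compositio Math. \textbf{142} (2006).

\bibitem{WW} M.~Wang and B.~R. Williams, \emph{On the renormalization and quantization of topological-holomorphic field theories}, arXiv:2407.08667.

\bibitem{Witten} E.~Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. \textbf{121} (1989).

\end{thebibliography}
\end{document}
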